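\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bbH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\LF}{\mathrm{LF}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\CRT}{\mathrm{CRT}^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\let\Re\undefined\DeclareMathOperator{\Re}{Re}
\let\Im\undefined\DeclareMathOperator{\Im}{Im}

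\begin{document}
\title{The Liouville quantum zipper at $\kappa=8$\\ and the boundary higher equations of motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ang described the quantum zipper for surfaces of Liouville conformal field theory (LCFT) when $\kappa\ne8$, and deduced the level two boundary BPZ equations under a coupling of the cosmological constants. We prove the $\kappa=8$ case of the zipper theorem. We then extend the BPZ theorem to all levels and remove the coupling: for every $\gamma\in(0,2)$ and every Kac weight $(r,s)$, correlation functions on the disk satisfy, as distributions, the higher equation of motion conjectured by Belavin and Belavin. Its right hand side is a polynomial in the boundary cosmological constants times a correlation function when $r\gamma^2<4s$, is given by the dual formula when $r\gamma^2>4s$, and involves a derivative insertion when $r\gamma^2=4s$. In particular the level two equation does not become homogeneous for $\gamma>\sqrt2$, contrary to earlier statements.
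\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The \emph{quantum zipper} of \cite{She,DMS} welds the boundary of a $\gamma$-Liouville quantum gravity (LQG) surface to itself, possibly after attaching random trees, and produces a Schramm-Loewner evolution (SLE) as the interface. Ang \cite{Ang} identified the law of this process when the surface comes from \emph{Liouville conformal field theory (LCFT)}, for all $\kappa\neq8$. From it he obtained the level two Belavin-Polyakov-Zamolodchikov (BPZ) equations \cite{BPZ} on the disk, which led to the structure constants of boundary LCFT \cite{ARSZ}.

We improve both results. Theorem~\ref{thm-zip} is the $\kappa=8$ zipper, left open in \cite{Ang}. Theorem~\ref{thm-hem} gives the differential equation for a degenerate boundary insertion of any level, with no relation imposed between the cosmological constants.

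Throughout, $\gamma\in(0,2)$ and
\[b=\frac\gamma2,\qquad Q=b+\frac1b,\qquad \Delta_\beta=\frac\beta2\Big(Q-\frac\beta2\Big).\]
We write $\cA_\phi,\cL_\phi$ for the LQG area and length measures, and $\LF_\bbH^{(\alpha_j,z_j)_j,(\delta,\infty)}$ for the law of the Liouville field on the upper half-plane. Our conventions are those of \cite{Ang} and are recalled in Section~\ref{sec-prelim}.

\subsection{The $\kappa=8$ LCFT zipper}

Let $\kappa\ge8$ and $\gamma=4/\sqrt\kappa$. Explore a quantum wedge of weight $2-\gamma^2/2$ by an independent $\SLE_\kappa$, and let $\cC_s$ be the curve-decorated surface covered when the explored area is $s$. The law of $(\cC_s)_{s\geq0}$ is called $\CRT_\kappa$; this process is the mating of a pair of continuum random trees. Sample
\[(\phi_0,(\cC_s)_s)\sim\LF_\bbH^{(-1/\sqrt\kappa,0),(\alpha_j,z_j)_j,(\delta,\infty)}\times\CRT_\kappa,\]
where $\alpha_j,\delta\in\R$ and the $z_j\in\overline\bbH$ are distinct. Weld the part of $\partial\cC_s$ lying on the boundary of the wedge to $(\bbH,\phi_0)$ by quantum length, matching the initial point of the curve with $0$. Embed the result in $\bbH$ so that the map $g$ from the original half-plane satisfies $g(z)-z\to0$ at $\infty$. Parametrizing so that the curve has half-plane capacity $2t$ gives a field $\phi_t$, a curve $\eta_t$ with base $W_t\in\R$, and a map $g_t$. The process runs until the \emph{continuation threshold}, when every neighborhood of $W_t$ has infinite quantum length. Put
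\[\cZ((a_j,p_j)_j)=\prod_{p_j\in\bbH}(2\Im p_j)^{-a_j^2/2}\prod_{j<k}\big(|p_j-p_k||p_j-\bar p_k|\big)^{-a_ja_k},\]
where coinciding points are merged by adding their weights.

\begin{theorem}\label{thm-zip}
Let $\kappa=8$ and $\gamma=\sqrt2$. Let $\tau$ be an a.s.\ finite stopping time for the filtration $\sigma(\eta_t)$ which does not exceed the continuation threshold. Then $(\phi_\tau,\eta_\tau)$ has law
\[\frac{\cZ((-\frac1{\sqrt\kappa},0),(\alpha_j,z_j)_j)}{\cZ((-\frac1{\sqrt\kappa},W_\tau),(\alpha_j,g_\tau(z_j))_j)}\,\LF_\bbH^{(-\frac1{\sqrt\kappa},W_\tau),(\alpha_j,g_\tau(z_j))_j,(\delta,\infty)}(d\phi)\,\mathrm{rSLE}^\tau_{\kappa,\rho}(d\eta),\]
where $\mathrm{rSLE}^\tau_{\kappa,\rho}$ is reverse $\SLE_\kappa$ with force points of weight $2\sqrt\kappa\alpha_j$ at $z_j$, stopped at $\tau$.
\end{theorem}

With \cite[Theorems 1.5, 1.7, 1.8]{Ang}, the LCFT zipper theorem thus holds for every $\kappa>0$. We take a limit $\kappa\downarrow8$, one of the routes proposed in \cite[Remark 5.12]{Ang}. Only areas and boundary lengths are passed to the limit, so no convergence of curves is needed.

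\subsection{Higher equations of motion}

Fix bulk points $z_j$ with weights $\alpha_j<Q$, boundary points $x_k\neq0$ with weights $\beta_k<Q$, and a weight $\delta<Q$ at $\infty$. Let $\mu(\cdot)$ be a function on $\R$ with $\Re\mu\ge0$ which is constant between consecutive points of $\{0\}\cup\{x_k\}_k$. Its values are the \emph{boundary cosmological constants}, and those immediately left and right of $0$ are called $\mu_L$ and $\mu_R$. Set $p=\sum_j\alpha_j+\sum_k\frac{\beta_k}2+\frac\delta2-Q$. For $\beta\in(-2p,Q)$, that is, within the Seiberg bounds, the correlation function is
\begin{equation}\label{eq-F}
F_\beta=\LF_\bbH^{(\frac\beta2,0),(\alpha_j,z_j)_j,(\frac{\beta_k}2,x_k)_k,(\frac\delta2,\infty)}\big[e^{-V}\big],\qquad V=\cA_\phi(\bbH)+\int_\R\mu(u)\,\cL_\phi(du).
\end{equation}
We view $F_\beta$ as a function of the $z_j$ and $x_k$, with the order of the boundary points fixed. Let $y$ run over the points $z_j,\bar z_j,x_k$, with $\Delta^y$ equal to $\Delta_{\alpha_j},\Delta_{\alpha_j},\Delta_{\beta_k}$ respectively. The operators
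\begin{equation}\label{eq-L}
L_{-n}=\sum_y\big((n-1)\Delta^yy^{-n}-y^{1-n}\partial_y\big),\qquad n\ge1,
\end{equation}
represent the negative part of the Virasoro algebra. By translation invariance, $L_{-1}$ is the derivative in the position of the insertion at $0$. For integers $r,s$ let
\[\beta_{r,s}=(1-r)b+(1-s)/b.\]
For $r,s\ge1$ let $D_{r,s}=L_{-1}^{rs}+\cdots$ be the polynomial in the $L_{-n}$ that creates the level $rs$ singular vector of weight $\Delta_{\beta_{r,s}}$ (Section~\ref{sec-vir}). Thus $D_{2,1}=L_{-1}^2+b^2L_{-2}$ and $D_{1,2}=L_{-1}^2+b^{-2}L_{-2}$. Write $\mu_L=\mu_{\theta_L}$ and $\mu_R=\mu_{\theta_R}$, where
\[\mu_\theta=\frac{\cos\theta}{\sqrt{\sin\pi b^2}},\qquad |\Re\theta|\le\frac\pi2 .\]
In the notation of \cite{Ang}, $\theta=\pi\gamma(\sigma-Q/2)$. With $\Lambda=\sqrt{\pi\Gamma(b^2)/\Gamma(1-b^2)}$, define
\begin{align*}
P_{r,s}&=\prod_{j=0}^{r-1}\Big[\cos\theta_L+(-1)^s\cos\big(\theta_R+(r-1-2j)\pi b^2\big)\Big],\\
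\wt P_{r,s}&=\prod_{j=0}^{s-1}\Big[\cos\frac{\theta_L}{b^2}+(-1)^r\cos\frac{\theta_R+(s-1-2j)\pi}{b^2}\Big],\\
K_{r,s}&=(-1)^{rs}\,b^{2r(1-s)}\Big(\frac\Lambda\pi\Big)^r\,P_{r,s}\prod_{i=-r}^{r-1}\Gamma(s+ib^2),\\
\wt K_{r,s}&=(-1)^{rs}\,b^{2s(r-1)}\Big(\frac{\Lambda^{1/b^2}}\pi\Big)^s\,\wt P_{r,s}\prod_{i=-s}^{s-1}\Gamma(r+i/b^2).
\end{align*}
These expressions are even in $\theta_L$ and in $\theta_R$, so they are functions of $(\mu_L,\mu_R)$. Let $K^\circ_{r,s}$ be $K_{r,s}$ with the factor $\Gamma(s-rb^2)$ replaced by $1/b$.

\begin{theorem}\label{thm-hem}
Let $\gamma\in(0,2)$ and $r,s\ge1$, and suppose $\beta_{r,s}>-2p$. The following hold in the sense of distributions.
\begin{enumerate}
\item[(i)] If $rb^2<s$, then $D_{r,s}F_{\beta_{r,s}}=K_{r,s}F_{\beta_{-r,s}}$.
\item[(ii)] If $rb^2>s$, then $D_{r,s}F_{\beta_{r,s}}=\wt K_{r,s}F_{\beta_{r,-s}}$.
\item[(iii)] If $rb^2=s$ and $\Re\mu>0$, then $F_Q':=\lim_{\beta\uparrow Q}F_\beta/(Q-\beta)$ exists and $D_{r,s}F_{\beta_{r,s}}=K^\circ_{r,s}F'_Q$.
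\end{enumerate}
\end{theorem}

We have $\beta_{-r,s}+\beta_{r,-s}=2Q$, and the weight appearing in (i) or (ii) is whichever of the two is below $Q$. Belavin and Belavin \cite[(3.6), (3.35)]{BB} conjectured (i) for all $r,s$, where weights above $Q$ are understood through the reflection relation. By \eqref{eq-R3} below, (ii) is exactly their conjecture in that range.

\begin{corollary}\label{cor-bpz}
In each case of Theorem~\ref{thm-hem}, the BPZ equation $D_{r,s}F_{\beta_{r,s}}=0$ holds if
\[\theta_L\pm\theta_R=(r-1-2j)\pi b^2+(s-1-2k)\pi\quad\text{for some }0\le j<r,\ 0\le k<s.\]
\end{corollary}

Indeed, a factor of $P_{r,s}$ and a factor of $\wt P_{r,s}$ then vanish. For $rs=2$ the corollary is the equation of \cite[Theorem 1.11]{Ang}, now including the case $(\gamma,\beta_{r,s})=(\sqrt2,-\gamma/2)$ excluded there.

Here is an outline of the proof. We induct on $(r,s)$, starting from an elementary identity for $(1,1)$. We place a level two insertion at a point $w$ close to $0$, with cosmological constants for which Ang's equation holds. That equation is Fuchsian in $w$, so the correlation function is asymptotic to a sum of two Frobenius series. Their leading coefficients are again correlation functions. Substituting both series into the $(r,s)$ equation gives the $(r+1,s)$ or $(r,s+1)$ equation. The coupling needed at $w$ leaves enough freedom to recover all $\mu_R$ by analytic continuation.

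Generating singular vectors by fusion goes back to \cite{BPZ,BFIZ}, and Dub\'edat \cite{Dub} made it rigorous for SLE partition functions. Proposition~\ref{prop-fusion} is a version of his algebraic lemma that keeps track of the constant. Our operator product estimates adapt ideas of \cite{KRV,RZ,ARSZ}.

We now compare with earlier results. Zhu \cite{Zhu} proved boundary BPZ equations of types $(r,1)$ and $(1,s)$ when the bulk cosmological constant is zero. For bulk insertions at all levels, see \cite{BW1,WX}. The boundary conformal bootstrap was recently established for $\gamma<\sqrt2$ \cite{GRW}; we do not use it. The closest works are by Cercl\'e \cite{Cer}, for correlation functions and also in the weak sense, and by Baverez and Wu \cite{BW2}, for states. They obtain the equations of type $(1,2)$, and of type $(2,1)$ for $\gamma<\sqrt2$, with constants that agree with ours:
\begin{gather*}
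K_{1,2}=(b^{-2}-1)(\mu_L+\mu_R),\\
K_{2,1}=\frac{b^2\Gamma(b^2)\Gamma(1-2b^2)}{\Gamma(1-b^2)}\big(\mu_L^2+\mu_R^2-2\mu_L\mu_R\cos\pi b^2-\sin\pi b^2\big).
\end{gather*}
Both papers leave the $(2,1)$ equation at $\gamma=\sqrt2$, and the higher levels, as open questions.

\begin{remark}
For $\gamma>\sqrt2$, Theorem~\ref{thm-hem} gives
\[(L_{-1}^2+b^2L_{-2})F_{-\gamma/2}=\frac{b^2}\pi\Lambda^{1/b^2}\Gamma(2-b^{-2})\Big(\cos\frac{\theta_L}{b^2}+\cos\frac{\theta_R}{b^2}\Big)F_{\frac4\gamma-\frac\gamma2}.\]
The right hand side is strictly positive when, for instance, $\mu$ is real and $\theta_L=\theta_R=0$. This contradicts the third case of \cite[Theorem 1.3]{Cer}, according to which it vanishes for all $\mu_L,\mu_R$ because of a freezing phenomenon. The same vanishing is stated for states in \cite[Theorem 1.2]{BW2}. We refer to the arXiv versions, and we have not located the discrepancy within those proofs. As a heuristic check, the mating-of-trees exponential in \cite[Section 7.2]{Ang} fails to be a martingale for generic $\mu_L,\mu_R$ for every $\kappa>4$, and this includes the range $\kappa\in(4,8)$ corresponding to $\gamma>\sqrt2$.
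\end{remark}

\subsection{Outlook}
We do not prove that $F_\beta$ is smooth in general. For the homogeneous level two equations, including the new case, smoothness follows from the hypoellipticity in \cite[Lemma 7.3]{Ang}. We also do not treat the higher equations at $\gamma=2$ or on other surfaces.

\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec-prelim} collects preliminaries. Section~\ref{sec-zip} proves Theorem~\ref{thm-zip} and is independent of the later sections. Section~\ref{sec-ope} proves the operator product expansion, Section~\ref{sec-fusion} the fusion identity, and Section~\ref{sec-hem} combines them to prove Theorem~\ref{thm-hem}.

\section{Preliminaries}\label{sec-prelim}

\subsection{The Liouville field}
Let $|z|_+=\max(|z|,1)$. Let $h\sim P_\bbH$ be the free boundary Gaussian free field (GFF), with covariance
\[G(z,w)=-\log|z-w|-\log|z-\bar w|+2\log|z|_++2\log|w|_+,\]
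and put $G(z,\infty)=2\log|z|_+$. The measure $\LF_\bbH^{(\alpha_j,z_j)_j,(\delta,\infty)}$ is the law of
\[\phi=h+\sum_j\alpha_jG(\cdot,z_j)+(\delta-Q)G(\cdot,\infty)+c\]
under $P_\bbH\times e^{(\sum\alpha_j+\delta-Q)c}dc$ multiplied by the constant
\[\prod_j|z_j|_+^{-2\alpha_j(Q-\alpha_j-\delta)}\prod_{z_j\in\bbH}(2\Im z_j)^{-\alpha_j^2/2}\prod_{j<k}e^{\alpha_j\alpha_kG(z_j,z_k)}.\]
The LQG measures are $\cA_\phi=\lim\eps^{\gamma^2/2}e^{\gamma\phi_\eps}dz$ and $\cL_\phi=\lim\eps^{\gamma^2/4}e^{b\phi_\eps}dx$. They are invariant under the coordinate change $g\bullet\phi=\phi\circ g^{-1}+Q\log|(g^{-1})'|$. We use the following standard facts \cite{HRV,AHS,JSW}.
\begin{itemize}
\item The area of a ball has all negative moments, and the length of a bounded interval has moments of order below $1/b^2$.
\item Locally, $\cA_h$ in $\bbH$ and $\cL_h$ depend continuously on $\gamma$ in $L^1$.
\item The measure $\cL_\phi(du)\LF(d\phi)$ equals $du$ times the Liouville field with the additional insertion $(b,u)$.
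\item Correlation functions are translation invariant, and homogeneous under dilations with the degree prescribed by the weights $\Delta$.
\end{itemize}

The equations of Theorem~\ref{thm-hem} are homogeneous, so in proving them we may assume $|z_j|,|x_k|>2$. We write $\la\cdot\ra_\beta$ for integration against the measure in \eqref{eq-F}. In the unit half-disk the field decomposes as its semicircle average at radius $e^{-t}$,
\[\bar\phi(t)=c+H+B_{2t}+\beta t,\qquad H=\sum_j\alpha_jG(0,z_j)+\sum_k\tfrac{\beta_k}2G(0,x_k),\]
plus the lateral part $h_{\rm lat}$ of $h$, plus a deterministic function of size $O(|z|)$. Here $B$ is a standard Brownian motion independent of $h_{\rm lat}$ and of the field outside the unit disk, and $h_{\rm lat}$ is stationary and mixing in $t$. If $X$ depends only on $h_{\rm lat}$ and the field outside radius $e^{-t}$, Girsanov's theorem gives
\begin{equation}\label{eq-tilt}
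\la X\ra_{\beta+2a}=\big\la e^{a\bar\phi(t)-a(a+\beta)t}X\big\ra_\beta .
\end{equation}

Let $\mathbf A$ be the quantum area of a fixed ball in $\bbH$ away from the closed unit disk, the boundary and the marked points. Then $\la e^{-\eps\mathbf A}\ra_\beta<\infty$ for all $\eps>0$. Define
\[\mathbb A_\rho=\{z\in\overline\bbH:\rho/e<|z|\le\rho\},\qquad \xi_\beta(q)=q(Q-\beta)-q^2 .\]
Sums over $\rho$ will range over $\{e^{-n}\}_{n\ge0}$.

\begin{lemma}\label{lem-moment}
Let $\beta>-2p$ and $\eps>0$. For $\rho\le1$ and $K>0$,
\begin{align*}
\big\la\min(1,K^2\cA_\phi(\mathbb A_\rho))\,e^{-\eps\mathbf A}\big\ra_\beta&\le CK^{q/b}\rho^{\xi_\beta(q)}&&\text{if }0<q<\min(2b,1/b),\\
\big\la\min(1,K\cL_\phi(\mathbb A_\rho))\,e^{-\eps\mathbf A}\big\ra_\beta&\le CK^{q/b}\rho^{\xi_\beta(q)}&&\text{if }0<q\le b,
\end{align*}
with $C$ locally uniform in all other parameters.
\end{lemma}
\begin{proof}
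Let $q\in(b,\min(2b,1/b))$, and consider a square of side $\ell$ at distance of order $\ell$ from $\R$. Conditioning on a semicircle average at scale $\ell$ and applying Jensen's inequality bounds the $(q/\gamma)$-th moment of its $\cA_h$-mass by $C\ell^{qQ-q^2}$. A bounded region contains $O(1/\ell)$ Whitney squares of side $\ell$, and $qQ-q^2-1=(q-b)(1/b-q)>0$. By subadditivity,
\begin{equation}\label{eq-whitney}
\E\big[\cA_h(\{|z|\le1,\ \Im z\le\ell\})^{q/\gamma}\big]\le C\ell^{(q-b)(1/b-q)} .
\end{equation}
So $\cA_h(\mathbb A_1)$ has a finite moment of order $q/\gamma$ for every $q<\min(2b,1/b)$.

For $\rho=e^{-t}$ we have $\cA_\phi(\mathbb A_\rho)\le Ce^{\gamma(c+B_{2t}+(\beta-Q)t)}A'$, where $A'$ has the law of $\cA_h(\mathbb A_1)$ and $(A',e^{-\gamma c}\mathbf A)$ is independent of $B_{2t}$. Use $\min(1,x)\le x^{q/\gamma}$. Integrating over $B_{2t}$ gives $\rho^{\xi_\beta(q)}$, and integrating over $c$ gives a negative power of $e^{-\gamma c}\mathbf A$. H\"older's inequality finishes the first bound. The second is proved in the same way with the power $q/b$.
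\end{proof}

The same bounds hold at each marked point. With dominated convergence, they show that $F_\beta$ is jointly continuous in $\gamma$, the weights, the points and $\mu$, and holomorphic in each cosmological constant on $\{\Re\mu>0\}$.

\subsection{The reflection coefficient}
Let $d=Q-\beta\in(0,b)$. Let $\wh Y$ be the two-sided process whose halves are independent copies of $B_{2t}-dt$ conditioned to stay negative. Let $\wh A,\wh L_1,\wh L_2$ be the area and the two boundary lengths of the field $\wh Y+h_{\rm lat}$ on the strip $\R\times(0,\pi)$. Put $\wh V(m)=e^{\gamma m}\wh A+e^{bm}(\mu_{\theta_1}\wh L_1+\mu_{\theta_2}\wh L_2)$ and
\begin{equation}\label{eq-Rdef}
R(\beta;\theta_1,\theta_2)=d\int_\R e^{-dm}\,\E\big[e^{-\wh V(m)}-1\big]\,dm .
\end{equation}
Subadditivity over unit intervals shows that $\wh A^{1/4}$ and $\wh L_i^{1/2}$ are integrable. By \cite[Theorem 1.3]{ARSZ}, extended from positive $\mu_{\theta_i}$ to $\Re\mu_{\theta_i}>0$ by holomorphy, $R$ is given by the formula of \cite{FZZ}:
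\begin{equation}\label{eq-FZZ}
R(\beta;\theta_1,\theta_2)=(\Lambda^2b^{2-2b^2})^{\frac d{2b}}\,\frac{\Gamma_b(-d)}{\Gamma_b(d)}\prod_{\pm,\pm}S_b\Big(\frac\beta2+\frac{\pm\theta_1\pm\theta_2}{2\pi b}\Big)^{-1}.
\end{equation}
Here $\Gamma_b$ is the double gamma function and $S_b(z)=\Gamma_b(z)/\Gamma_b(Q-z)$. For $\chi\in\{b,1/b\}$ they satisfy
\begin{equation}\label{eq-shift}
\Gamma_b(z+\chi)=\frac{\sqrt{2\pi}\,\chi^{\chi z-1/2}}{\Gamma(\chi z)}\Gamma_b(z),\qquad S_b(z+\chi)=2\sin(\pi\chi z)S_b(z).
\end{equation}

\subsection{Singular vectors and Frobenius series}\label{sec-vir}
The Virasoro algebra has relations $[L_m,L_n]=(m-n)L_{m+n}+\frac{1+6Q^2}{12}(m^3-m)1_{m+n=0}$. Let $\mathcal U$ be the enveloping algebra of the span of $\{L_{-n}\}_{n\ge1}$, and let $M=\mathcal Uv$ be the Verma module of weight $\Delta_{\beta_{r,s}}$. A vector is \emph{singular} if it is killed by all $L_n$ with $n\ge1$. We use three results of Feigin and Fuchs \cite{FF,IK}.
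\begin{enumerate}
\item[(V1)] There is a unique $D_{r,s}=L_{-1}^{rs}+\dots\in\mathcal U$ of degree $rs$ such that $D_{r,s}v$ is singular. Its coefficients are Laurent polynomials in $b^2$.
\item[(V2)] If $b^2$ is irrational, every homogeneous singular vector of $M$ is a multiple of $v$ or of $D_{r,s}v$.
\item[(V3)] For every $\alpha$, if $L_{-n}$ acts as $(n-1)\Delta_\alpha w^{-n}-w^{1-n}\partial_w$, then $D_{r,s}w^{-\alpha\beta_{r,s}/2}=0$.
\end{enumerate}

For $\chi\in\{b,1/b\}$ define
\[T_\Delta=\chi^{-2}\partial_w^2-w^{-1}\partial_w+\Delta w^{-2}+\sum_{k\ge1}w^{k-2}L_{-k},\qquad \wh L_n=L_n-w^{n+1}\partial_w-(n+1)\Delta_{-\chi}w^n .\]
For $\Delta=\Delta_\beta$, the indicial polynomial of $T_\Delta$ is $\chi^{-2}(m-\lambda_-)(m-\lambda_+)$, where
\[\lambda_-=\chi\beta/2,\qquad\lambda_+=\lambda_-+\nu,\qquad\nu=\chi(Q-\beta).\]
If $m$ is a root and $2m-\chi Q=\pm\nu$ is not an integer, then $T_\Delta$ kills the formal series
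\begin{equation}\label{eq-U}
U_m=\sum_{k\ge0}w^{m+k}N_k,\qquad N_0=1,\qquad k(k+2m-\chi Q)N_k=-\chi^2\sum_{j=1}^kL_{-j}N_{k-j},
\end{equation}
whose coefficients lie in $\mathcal U$.

\section{The $\kappa=8$ LCFT zipper}\label{sec-zip}

In this section we prove Theorem~\ref{thm-zip}. Fix $T>0$ and $\varrho\in C_c^\infty(\bbH)$ with integral $1$. Let $B$ be a Brownian motion, $h\sim P_\bbH$, and $N$ a standard Gaussian, all independent. For $\kappa\in[8,9]$ and $\gamma=4/\sqrt\kappa$, let $g_{t,T}$ be the reverse Loewner flow driven by $W=\sqrt\kappa B$, write $g_t=g_{0,t}$, and let $\eta_t$ be its curves. Set
\[\phi_T=h(\cdot-W_T)+\tfrac\gamma2\log|\cdot-W_T|+c,\qquad\phi_t=g_{t,T}^{-1}\bullet\phi_T,\]
with $c$ chosen so that $(\phi_0,\varrho)=N$. By Sheffield's coupling \cite[Proposition 4.1]{Ang}, each $\phi_t(\cdot+W_t)$ has the law of $h+\frac\gamma2\log|\cdot|$ modulo additive constant.

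If $c$ were sampled from Lebesgue measure, $(\phi_T,\eta_T)$ would have the law in Theorem~\ref{thm-zip} with $\delta=Q+\frac\gamma4$ and no points $z_j$. Our probability measure is that law weighted by the Gaussian density at $(\phi_0,\varrho)$. So for $\kappa>8$, \cite[Theorem 1.8]{Ang} says that $(\phi_t,\eta_t)_{t\le T}$ is the zipper process started from $\phi_0$.

\begin{proposition}\label{prop-zip}
For $\kappa=8$ there is, on an extended probability space, a process $(\cC_s)$ with law $\CRT_8$ independent of $\phi_0$, such that $(\phi_t,\eta_t)_{t\le T}$ is obtained by welding $(\cC_s)$ to $\phi_0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm-zip}]
Undo the weighting, which depends only on $\phi_0$. Since $T$ is arbitrary, the zipper with $\delta=Q+\frac\gamma4$ and no points $z_j$ has the law of Sheffield's coupling. As in \cite[Lemma 5.6]{Ang}, this gives the theorem for these insertions at every stopping time.

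The general case is deduced from this one in \cite[Proposition 4.5 and Section 5.4]{Ang}. That deduction uses only Girsanov's theorem and Sheffield's coupling with force points, which hold for all $\kappa$. The assumption $\kappa\neq8$ enters there solely through the special case just proved.
\end{proof}

The sets $\mathcal K_u=(\bbH\setminus g_{T-u,T}(\bbH))-W_T$ are the hulls of a forward $\SLE_\kappa$ independent of $h$. The area zipped in by time $t$ is $a_t=\cA_{\phi_T}(W_T+(\mathcal K_T\setminus \mathcal K_{T-t}))$. For $x$ so large that $\pm x$ are not reached by time $T$, the changes in boundary length are
\[X_t=\cL_{\phi_t}([g_t(-x),W_t])-\cL_{\phi_0}([-x,0]),\qquad Y_t=\cL_{\phi_t}([W_t,g_t(x)])-\cL_{\phi_0}([0,x]).\]
They do not depend on $x$.

\begin{lemma}\label{lem-conv}
For each $t\le T$, as $\kappa\downarrow8$ the variables $\phi_t,a_t,X_t,Y_t$ converge in probability to their values at $\kappa=8$. Here a field is identified with its pairings with a countable dense family of test functions.
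\end{lemma}
\begin{proof}
The maps $g_{t,T}$ converge locally uniformly in $\bbH$. Hence pushforwards of test functions converge in $C_c^\infty(\bbH)$, and $c$ and $\phi_t$ converge a.s.

\emph{Lengths.} Let $\zeta^\kappa$ be $\phi_t(\cdot+W_t)-\frac\gamma2\log|\cdot|$, normalized so that $(\zeta^\kappa,\varrho)=0$. Its law does not depend on $\kappa$, and $\zeta^\kappa\to\zeta^8$. By Lusin's theorem, $f(\zeta^\kappa)\to f(\zeta^8)$ in probability for any measurable $f$ with values in a Polish space. Apply this to the $\sqrt2$-LQG length measure and use continuity in $\gamma$. We find that $\cL_{\phi_t}$ converges locally weakly in probability. The limit has no atoms, and $W_t$ and $g_t(\pm x)$ converge, so $X_t$ and $Y_t$ converge.

\emph{Areas.} Let $Z_u$ be the image of $z\in\bbH$ under the centered forward flow, run for all times, and let $\tau_z$ be the time at which $Z$ hits $0$. By It\^o's formula, $\Re\,(Z_u/i)^{1-4/\kappa}$ is a positive local martingale comparable to $|Z_u|^{1-4/\kappa}$, and $(\Re Z_u)^2-\kappa u$ is a local submartingale. Stopping when $|Z|=R>1$ gives
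\[\mathbb P[\tau_z>u]\le CR^{-1/2}+R^2/(8u)\qquad\text{for }|z|=1,\ \kappa\in[8,9].\]
Now fix $z$, and stop when the flow for $\kappa=8$ first reaches modulus $\eps$. For $\kappa$ close to $8$ the flow has not yet hit $0$ and has modulus at most $2\eps$. By the Markov property, scaling and the last display, the remaining time is $O(\eps^2)$ in probability, uniformly in $\kappa$. Hence $\tau_z$ converges in probability as $\kappa\downarrow8$.

By scaling, $\mathbb P[\tau_z=u]=0$ for a.e.\ $z$ when $\kappa=8$. So the Lebesgue measure of the symmetric difference between $\mathcal K_u$ and its version at $\kappa=8$ tends to $0$ in probability. The hulls are independent of $h$. A first moment bound and continuity in $\gamma$ therefore give convergence of the quantum area of $\mathcal K_u$ inside any compact subset of $\bbH$. The hulls have tight diameters, and the area near $\R$ is uniformly small by \eqref{eq-whitney}. Thus $a_t$ converges.
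\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-zip}]
For $\kappa>8$ we have $(X_t,Y_t)=Z^\kappa(a_t)$, where $Z^\kappa$ is the boundary length process of $(\cC_s)$. It is a planar Brownian motion independent of $\phi_0$, with covariance continuous in $\kappa\ge8$ \cite[Proposition 1.3]{Ang}. Take a subsequential limit in law of $(B,h,N,Z^\kappa)$. By Lemma~\ref{lem-conv}, at $\kappa=8$ we obtain a mating-of-trees Brownian motion $Z$, independent of $\phi_0$, with
\begin{equation}\label{eq-XYZ}
(X_t,Y_t)=Z(a_t)\qquad\text{for all }t\text{ in a countable dense subset of }[0,T].
\end{equation}
Let $(\cC_s)\sim\CRT_8$ be the process determined by $Z$. We must identify it with the surface that has been zipped in.

First consider the quantum wedge with its independent $\SLE_8$, parametrized by area. By the mating-of-trees theorem \cite[Theorem 1.4.1]{DMS}, the piece traced during $[s,s+u]$ has the law of $\cC_u$ and is independent of the other increments of the boundary length process. As that process determines the whole surface, the piece is a measurable function $\Phi_u$ of its own boundary length process; see also \cite[Lemma 2.17]{AG}. The law of $\cC_u$ is invariant under time reversal \cite[Lemma 2.10]{Ang}. By Fubini's theorem, the following holds a.s.
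\begin{enumerate}
\item[$(*)$] For Lebesgue a.e.\ pair of area times, the piece traced between them, run in either direction, is obtained by applying $\Phi$ to its boundary length process in that direction.
\end{enumerate}
This property is unaffected by shifting the area parameter. For a given segment of the curve, it involves the field only in a neighborhood of that segment.

After any positive time $\SLE_8$ stays a positive distance from its starting point, by transience \cite{LSW} and scaling. On a compact subset of $\overline\bbH\setminus\{0\}$, the law of $\phi_T(\cdot+W_T)$ given the curve is absolutely continuous with respect to that of a suitably embedded wedge. Indeed, in the embedding of \cite[Definition 2.6]{Ang} the wedge field is a GFF plus a smooth function outside the unit half-disk, and we may rescale. Therefore $(*)$ holds for $(\phi_T,\eta_T)$. For the same reason, $(X_t,Y_t)$ is continuous on $[0,T)$, and the quantum lengths on the two sides of the outer boundary of $\eta_T$ agree.

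Run $\eta_T$ backwards from its tip and parametrize it by area. By \eqref{eq-XYZ} its boundary length process is $Z|_{[0,a_T]}$. By $(*)$, for a.e.\ $0<s<s'<a_T$, its piece between times $s$ and $s'$ is isomorphic to the corresponding piece of $\cC_{a_T}$. These isomorphisms match the parametrized curves, so they are compatible. Each interior point of the hull is interior to one of the pieces, because the curve is continuous and has its endpoints on the boundary of the hull. So the isomorphisms combine to identify the decorated hull with $\cC_{a_T}$. The remaining marked points also match, since they are determined by the infima of the coordinates of $Z$.

Hence $(\bbH,\phi_T,\eta_T)$ is a conformal welding of $\cC_{a_T}$ to $(\bbH,\phi_0)$ by quantum length. Such a welding is unique \cite[Section 2.5]{Ang}, and earlier times are recovered by unzipping.
\end{proof}

\section{The operator product expansion}\label{sec-ope}

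Fix $\chi\in\{b,1/b\}$ and suppose that $I=(\chi-2p,Q)$ contains $0$. For $\beta\in I$ and $w\in(0,\frac14)$, let $F^\chi_\beta(w)$ be the correlation function \eqref{eq-F} with an additional insertion $(-\frac\chi2,w)$. The cosmological constants to the left of $0$, on $(0,w)$, and to the right of $w$ are $\mu_L,\mu_M,\mu_R$, and $\mu^w(\cdot)$ denotes the resulting function. Throughout this section we assume
\begin{equation}\label{eq-couple}
\mu_M=-\mu_R\ \text{ if }\chi=1/b,\qquad(\mu_M,\mu_R)=(\mu_{\theta+\pi b^2},\mu_\theta)\ \text{ if }\chi=b,
\end{equation}
with all real parts nonnegative. Then the BPZ equation \cite[Theorem 1.11]{Ang} holds at $w$. After eliminating the derivative at $0$ by translation invariance, it reads
\begin{equation}\label{eq-bpz}
T_{\Delta_\beta}F_\beta^\chi=0,
\end{equation}
where the $L_{-k}$ act by \eqref{eq-L} and the series in $T_{\Delta_\beta}$ converges. The case $\chi=b=1/\sqrt2$ is excluded in \cite{Ang}, but it follows in the sense of distributions by continuity in $b$.

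\begin{proposition}\label{prop-ope}
For $\beta$ in a complex neighborhood of $I$ with $\nu\notin\Z$, there are distributions $f_\beta,g_\beta$ in the points $z_j,x_k$, holomorphic in $\beta$, such that
\[F^\chi_\beta(w)\sim U_{\lambda_-}f_\beta+U_{\lambda_+}g_\beta\qquad\text{as }w\to0.\]
This is an asymptotic expansion to all orders after pairing with any test function. For real $\beta$:
\begin{enumerate}
\item[(a)] $f_\beta=F_{\beta-\chi}$.
\item[(b)] If $\chi=b$, $\Re\mu^w>0$ and $\beta<1/b$, then $g_\beta=C(\beta)F_{\beta+b}$, where
\[C(\beta)=-\frac{\Gamma(\nu-b^2)\Gamma(-\nu)}{\Gamma(-b^2)}\Big(\mu_L+\frac{\cos(\theta+\pi\nu)}{\sqrt{\sin\pi b^2}}\Big).\]
\item[(c)] If $\chi=b$, $\Re\mu^w>0$ and $\beta>1/b$, then $g_\beta=R(\beta;\theta_L,\theta+\pi b^2)F_{2Q-\beta-b}$.
\end{enumerate}
\end{proposition}

Here the points range over an arbitrary relatively compact set of configurations. By holomorphy, we will need to prove (b) and (c) only on convenient intervals of $\beta$.

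\subsection{Existence of the expansion}
From the definition of the Liouville field,
\begin{gather*}
F^\chi_\beta(w)=w^{\chi\beta/2}(1+O(w))\,\Phi(\beta,w),\qquad\Phi(\beta,w)=\la e^{-V_w}\ra_{\beta-\chi},\\
V_w=\int_\bbH|1-w/z|^{2b\chi}\cA_\phi(dz)+\int_\R\mu^w(u)|1-w/u|^{b\chi}\cL_\phi(du),
\end{gather*}
where the factor $1+O(w)$ does not depend on $\beta$. Note that $\Re V_w\ge\eps\mathbf A$ for some $\eps>0$.

\begin{lemma}\label{lem-hol}
The function $\Phi(\cdot,w)$ extends holomorphically to a neighborhood of $I$. It is bounded there uniformly in $w$, and locally uniformly in $\beta$ and the points. Likewise $F_\beta$ extends holomorphically near $(-2p,Q)$. For $\beta\in I$, $\Phi(\beta,w)\to F_{\beta-\chi}$ as $w\to0$.
\end{lemma}
\begin{proof}
Let $V_w^n$ be the part of $V_w$ coming from $|z|>e^{-n}$, and $\Phi_n(\beta)=\la e^{-V_w^n}\ra_{\beta-\chi}$. Formula \eqref{eq-tilt}, with any $t\ge n$, extends $\Phi_n(\beta+2a)$ holomorphically in $a$. The modulus of the exponential in \eqref{eq-tilt} is $e^{(\Im a)^2t}$ times its value at $\Re a$.

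On $\mathbb A_\rho$ we have $|1-w/z|\le C/\rho$, and $\xi_{\beta-\chi}(q)-q\chi=\xi_\beta(q)$. So Lemma~\ref{lem-moment} gives
\[|\Phi_{n+1}(\beta+2a)-\Phi_n(\beta+2a)|\le C\exp\big(n(\Im a)^2-n\,\xi_{\beta+2\Re a}(q)\big).\]
For small $q$ and then small $|a|$ this is summable, uniformly in $w$. The case $\chi=0$ of this argument treats $F_\beta$. The last claim follows because $\Phi_n\to\la e^{-V^n}\ra_{\beta-\chi}$ as $w\to0$ for each $n$, where $V^n$ is the part of $V$ coming from $|z|>e^{-n}$.
\end{proof}

\begin{proof}[Proof of the expansion and of (a)]
Equation \eqref{eq-bpz} persists for complex $\beta$. For a test function $\psi$ of the points, let $u_\psi(w)=\int F^\chi_\beta(w)\psi$. By Lemma~\ref{lem-hol} and Taylor expansion of the coefficients in \eqref{eq-bpz}, for every $N$,
\[\chi^{-2}(w\partial_w-\lambda_-)(w\partial_w-\lambda_+)u_\psi=-\sum_{k=1}^Nw^ku_{L_{-k}^t\psi}+O(w^{\Re\lambda_-+N+1}),\]
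where $L_{-k}^t$ is the transpose of $L_{-k}$.

Suppose that every $u_\psi$ is a finite combination of powers $w^{\lambda_\pm+k}$ with $k\ge0$, plus $O(w^m)$, where $m\notin\Re\lambda_\pm+\Z$. This holds with the empty combination if $m<\Re\lambda_-$. The right hand side is then a combination of such powers with $k\ge1$, plus $O(w^{m+1})$. None of these exponents is an indicial root, because $\nu\notin\Z$. Variation of constants gives the supposition with $m+1$ in place of $m$.

At each step the coefficients are obtained from absolutely convergent integrals and from values of $u_\psi$ at fixed points. They are therefore distributions in $\psi$ and holomorphic in $\beta$. Substituting into the equation shows that they satisfy the recursion \eqref{eq-U}. For real $\beta$ we have $\nu>0$, so (a) follows from Lemma~\ref{lem-hol}.
\end{proof}

For the rest of the section $\chi=b$ and $\Re\mu^w>0$. When $0<\nu<1$ the expansion gives
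\begin{equation}\label{eq-g}
g_\beta=\lim_{w\to0}w^{-\nu}\la e^{-V_w}-e^{-V}\ra_{\beta-b}.
\end{equation}
All bounds below are locally uniform in the points, so it suffices to compute this limit pointwise. We compare potentials one region at a time, using the inequality
\[|e^{-x}-e^{-x'}|\le|x-x'|e^{-\min(\Re x,\Re x')}.\]
In particular, changing the densities on a region by a factor $1+O(\eta)$, for small $\eta$, changes the exponential by at most $C\eta\min(1,\text{mass of the region})e^{-\eps\mathbf A}$.

\subsection{Case: $\beta<1/b$}
\begin{proof}[Proof of (b)]
By holomorphy we may assume $\beta\in(b,1/b)$, so that $\nu\in(b^2,1)$. Let
\[V_w'=V+\int_{-1}^1m_w(u)\,\cL_\phi(du),\qquad m_w(u)=\mu^w(u)|1-w/u|^{b^2}-\mu(u).\]

We first replace $V_w$ by $V_w'$ in \eqref{eq-g}. The region outside the unit disk costs $O(w)$. Inside it, only the area terms differ. By Lemma~\ref{lem-moment} they cost at most a constant times
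\[\sum_{\rho\ge w}\frac w\rho\,\rho^{\xi_{\beta-b}(q)}+\sum_{\rho<w}\Big(\frac w\rho\Big)^{qb}\rho^{\xi_{\beta-b}(q)} .\]
We have $\xi_{\beta-b}(b)=\nu$, $\xi_{\beta-b}'(b)=1/b-\beta>0$ and $\xi_\beta(b)>0$. So for $q$ slightly larger than $b$ both sums are $o(w^\nu)$.

Next, interpolate linearly between $V$ and $V_w'$ and root the length measure:
\[\la e^{-V_w'}-e^{-V}\ra_{\beta-b}=-\int_0^1\!\!\int_{-1}^1m_w(u)|u|^{b^2-b\beta}\,\Psi(w,u,t)\,du\,dt .\]
Here $|u|^{b^2-b\beta}\Psi$ is the integral of $e^{-(1-t)V-tV_w'}$ against the Liouville field with the additional insertion $(b,u)$. The function $\Psi$ is bounded.

For fixed $v\ne0$ we claim that $\Psi(w,wv,t)\to F_{\beta+b}$. Let $K=2\max(1,|v|)$. Outside radius $Kw$, the densities relative to the field with weight $\beta+b$ at $0$ are bounded and tend to $1$. Inside radius $Kw$, put $\tau=-\log(Kw)$. By scaling, the area and length there are at most $e^{\gamma(B_{2\tau}+(\beta+b-Q)\tau)}$ and $e^{b(B_{2\tau}+(\beta+b-Q)\tau)}$ times tight random variables. They tend to $0$ since $\beta+b<Q$, which proves the claim.

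Substituting $u=wv$ and using dominated convergence, we get $g_\beta=-JF_{\beta+b}$ with
\[J=\int_\R\Big(\big(\mu_L1_{v<0}+\mu_M1_{0<v<1}+\mu_R1_{v>1}\big)|v-1|^{b^2}-\big(\mu_L1_{v<0}+\mu_R1_{v>0}\big)|v|^{b^2}\Big)|v|^{-b\beta}dv .\]
This converges absolutely because $b\beta<1$ and $\nu<1$. It is a combination of analytically continued beta integrals, and the reflection formula for $\Gamma$ gives
\[-J=\frac{\Gamma(1-b\beta)\Gamma(1+b^2)\Gamma(-\nu)}\pi\Big(\mu_L\sin\pi b^2+\mu_M\sin\pi\nu-\mu_R\sin\pi(\nu-b^2)\Big).\]
Finally $1-b\beta=\nu-b^2$, and
\[\cos(\theta+\pi b^2)\sin\pi\nu-\cos\theta\,\sin\pi(\nu-b^2)=\sin(\pi b^2)\cos(\theta+\pi\nu).\]
Hence $-J=C(\beta)$.
\end{proof}

\subsection{Case: $\beta>1/b$}
\begin{proof}[Proof of (c)]
By holomorphy we may assume $d=Q-\beta<b/12$, so that $\nu=bd<b^2/12$. Split $V_w=V^{\rm out}+V^{\rm in}$ at radius $w^2$, and write $\beta'=\beta-b$ and $\beta''=\beta'+2d=2Q-\beta-b$.

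We first compare $V^{\rm out}$ with $V$. The region $|z|\ge\sqrt w$ costs $O(\sqrt w)$. In the remaining region we apply Lemma~\ref{lem-moment} with $q=b/4$ to each potential separately. For $\hat\beta\in\{\beta',\beta''\}$ this gives
\[\la|e^{-V^{\rm out}}-e^{-V}|\ra_{\hat\beta}\le C\sqrt w+C\sum_{\rho\le e\sqrt w}\rho^{\xi_{\hat\beta}(q)}+C\sum_{w^2\le\rho\le w}(w/\rho)^{qb}\rho^{\xi_{\hat\beta}(q)} .\]
We have $\xi_{\beta'}(q)\ge3b^2/16$ and $\xi_{\beta''}(q)\ge b^2/6$. So the bound is $O(w^{3b^2/32})=o(w^\nu)$ for $\beta'$, and is $o(1)$ for $\beta''$. It remains to study $\la e^{-V^{\rm out}}(e^{-V^{\rm in}}-1)\ra_{\beta'}$.

Let $\tau=\log(1/w)$ and $Y(t)=\bar\phi(t)-Qt+b(t-\tau)$. In the strip coordinate $z=e^{-t+i\vartheta}$, the field $\phi+b\log|1-w/z|$ equals $Y(t)+h_{\rm lat}+O(w)$ for $t\ge2\tau$. After time $2\tau$, $Y$ is a Brownian motion with variance $2$ and drift $-d$.

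We apply Williams' decomposition \cite{Wil} to this motion. Its maximum $m$ has density $d\,e^{-d(m-Y(2\tau))}$ on $(Y(2\tau),\infty)$. Seen from the time of the maximum, $Y-m$ is an independent copy of $\wh Y$, started at the first time at which $\wh Y$ equals $Y(2\tau)-m$. Let $V^{\rm in}(m)$ be the inner potential built in this way.

The factor $e^{dY(2\tau)}$ is exactly $w^\nu$ times the exponential in \eqref{eq-tilt}, taken with weight $\beta'$, $a=d$ and $t=2\tau$. Hence
\begin{equation}\label{eq-will}
w^{-\nu}\la e^{-V^{\rm out}}(e^{-V^{\rm in}}-1)\ra_{\beta'}=d\int_\R e^{-dm}\big\la1_{Y(2\tau)<m}\,e^{-V^{\rm out}}(e^{-V^{\rm in}(m)}-1)\big\ra_{\beta''}\,dm ,
\end{equation}
where the bracket includes the expectation over $\wh Y$.

By stationarity of $h_{\rm lat}$, $|V^{\rm in}(m)|$ is at most a constant times a copy of $e^{\gamma m}\wh A+e^{bm}(\wh L_1+\wh L_2)$. Thus $\E|e^{-V^{\rm in}(m)}-1|^2\le C\min(1,e^{bm/2})$. Apply the Cauchy--Schwarz inequality for fixed $c$, and use the negative moments of $\mathbf A$ to integrate over $c$. This bounds the bracket in \eqref{eq-will} by $C\min(1,e^{bm/4})$, which is integrable against $e^{-dm}dm$.

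Now fix $m$. Under $\la\cdot\ra_{\beta''}$ we have $Y(2\tau)=c+H+B_{4\tau}+(2d-b)\tau\to-\infty$, and we may replace $V^{\rm out}$ by $V$. The potential $V^{\rm in}(m)$ differs by $o(1)$ in probability from $\wh V(m)$, with cosmological constants $\mu_L$ and $\mu_M$, computed from a shift of $h_{\rm lat}$. This shift is independent of $h_{\rm lat}$ and tends to $\infty$. Since $h_{\rm lat}$ is mixing, the bracket converges to $F_{\beta''}\,\E[e^{-\wh V(m)}-1]$. Dominated convergence and \eqref{eq-Rdef} give (c).
\end{proof}

\section{Fusion of singular vectors}\label{sec-fusion}

This section is purely algebraic. Fix $r,s\ge1$. Put $(r',s')=(r+1,s)$ if $\chi=b$, and $(r',s')=(r,s+1)$ if $\chi=1/b$, so that $\beta_{r',s'}=\beta_{r,s}-\chi$. Let
\[\lambda=\chi\beta_{r,s}/2,\qquad\lambda^\sharp=\lambda+r's'-rs .\]
Then $\lambda^\sharp$ is an indicial root for the weight $\Delta_{\beta_{r,s}}+rs=\Delta_{\beta_{-r,s}}=\Delta_{\beta_{r,-s}}$. More precisely,
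\begin{equation}\label{eq-roots}
\lambda^\sharp=\lambda_+(\beta_{-r,s})=\lambda_-(\beta_{r,-s})\ \text{ if }\chi=b,\qquad\lambda^\sharp=\lambda_-(\beta_{-r,s})\ \text{ if }\chi=1/b.
\end{equation}
Write $\wh D_{r,s}$ for $D_{r,s}$ with each $L_{-n}$ replaced by $\wh L_{-n}$.

\begin{proposition}\label{prop-fusion}
If $2\lambda-\chi Q$ and $2\lambda^\sharp-\chi Q$ are not integers, then
\[\wh D_{r,s}U_\lambda=\mathsf a\,U_{\lambda^\sharp}D_{r',s'},\qquad\mathsf a=(-\chi^2)^{r's'-rs}\,\frac{\Gamma(1+2\lambda-\chi Q)}{\Gamma(1+2\lambda^\sharp-\chi Q)}\neq0 .\]
\end{proposition}
\begin{proof}
By (V1) and continuity we may assume that $b^2$ is irrational. Let $M=\mathcal Uv$ be the Verma module of weight $\Delta_{\beta_{r',s'}}$. The $\wh L_n$ represent the Virasoro algebra on formal series in $w$ with coefficients in $M$. Using $\Delta_{-\chi}=-\frac12-\frac34\chi^2$ and $1+6Q^2=13+6\chi^2+6\chi^{-2}$, a direct computation gives
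\begin{equation}\label{eq-comm}
\begin{aligned}
(\wh L_1-4w)T_\Delta-T_\Delta\wh L_1&=2w^{-1}(\wh L_0-\Delta),\\
(\wh L_2-6w^2)T_\Delta-T_\Delta\wh L_2&=4(\wh L_0-\Delta)+3w^{-1}\wh L_1 .
\end{aligned}
\end{equation}

Let $u=U_\lambda v$ and $\Delta=\Delta_{\beta_{r,s}}$. Then $T_\Delta u=0$, and $\wh L_0u=\Delta u$ because $\Delta_{\beta-\chi}=\Delta_\beta+\Delta_{-\chi}+\chi\beta/2$. By \eqref{eq-comm}, $T_\Delta\wh L_1u=0$. The series $\wh L_1u$ contains only exponents $\lambda+k$ with $k\ge1$. None of them is an indicial root, so $\wh L_1u=0$. The same reasoning now gives $\wh L_2u=0$, and hence $\wh L_nu=0$ for all $n\ge1$. Applying this argument with $\Delta+rs$ in place of $\Delta$ shows that $u^\sharp=U_{\lambda^\sharp}D_{r',s'}v$ is also killed by all $\wh L_n$ with $n\ge1$.

Since $u$ is a highest weight vector of weight $\Delta_{\beta_{r,s}}$, the series $\wh D_{r,s}u$ is killed by these $\wh L_n$ too. It has the form $\sum_{k\geq0}w^{\lambda-rs+k}y_k$ with $y_k\in M$ of level $k$, and $y_0=0$ by (V3). The first nonzero coefficient of any series killed by all $\wh L_n$ with $n\ge1$ is a singular vector. So by (V2), $y_k=0$ for $k<r's'$, and $y_{r's'}=\mathsf aD_{r',s'}v$ for some scalar $\mathsf a$. By (V2) again, $\wh D_{r,s}u-\mathsf au^\sharp=0$. As $M$ is free over $\mathcal U$, this is the claimed identity.

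To find $\mathsf a$, apply the character of $\mathcal U$ sending $L_{-1}$ to $t=-\chi^{-2}$ and all other $L_{-n}$ to $0$. It sends $D_{r',s'}$ to $t^{r's'}$, and by \eqref{eq-U} it sends $U_m$ to the Bessel function
\[w^m\,{}_0F_1(;1+2m-\chi Q;w)\sim\frac{\Gamma(1+2m-\chi Q)}{2\sqrt\pi}\,w^{\chi Q/2-1/4}e^{2\sqrt w}\qquad(w\to+\infty).\]
Each $w$-derivative of this function gains a factor $O(w^{-1/2})$. So $\wh D_{r,s}$ acts on it as $t^{rs}(1+o(1))$. Comparing the two sides as $w\to\infty$ gives
\[t^{rs}\,\Gamma(1+2\lambda-\chi Q)=\mathsf a\,t^{r's'}\,\Gamma(1+2\lambda^\sharp-\chi Q).\qedhere\]
\end{proof}

\section{The higher equations of motion}\label{sec-hem}

In this section we prove Theorem~\ref{thm-hem}. The induction step is Lemma~\ref{lem-step}, and Lemma~\ref{lem-const} checks the constants. We keep the notation of Section~\ref{sec-fusion}. The arguments of $K_{r,s}$ and $\wt K_{r,s}$, when shown, are $(\theta_L,\theta_R)$.

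\begin{lemma}\label{lem-step}
Assume $\beta_{r',s'}>-2p$, the coupling \eqref{eq-couple}, and the hypothesis of Proposition~\ref{prop-fusion}. Suppose that case (i) or (ii) of Theorem~\ref{thm-hem} holds for $(r,s)$ and all configurations. Let $\beta^\sharp$ be the weight on its right hand side, and let $K$ be its constant evaluated at $(\mu_L,\mu_M)$. Then
\[\mathsf a\,D_{r',s'}F_{\beta_{r',s'}}=\begin{cases}Kf_{\beta^\sharp}&\text{if }\lambda^\sharp=\lambda_-(\beta^\sharp),\\ Kg_{\beta^\sharp}&\text{if }\lambda^\sharp=\lambda_+(\beta^\sharp).\end{cases}\]
\end{lemma}
\begin{proof}
Regard $w$ as one more marked point. The $(r,s)$ equation then reads
\[\wh D_{r,s}F^\chi_{\beta_{r,s}}=KF^\chi_{\beta^\sharp}.\]
Pair it with $\psi\cdot\vartheta(w/\eps)$, where $\psi$ is a test function of the other points and $\vartheta\in C_c^\infty(0,\infty)$. All derivatives then fall on the test functions. So we may insert the expansions of Proposition~\ref{prop-ope} and compare powers of $\eps$, that is, compare the two sides as formal series in $w$.

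On each side, the exponents of the two Frobenius series are distinct modulo $\Z$. By Propositions~\ref{prop-ope}(a) and~\ref{prop-fusion}, the coefficient of $w^{\lambda^\sharp}$ on the left is $\mathsf aD_{r',s'}F_{\beta_{r',s'}}$. On the right it is $K$ times the leading coefficient of the series with exponent $\lambda^\sharp$.
\end{proof}

\begin{lemma}\label{lem-const}
Let $b^2$ be irrational and $\chi=b$. As identities of meromorphic functions of the angles,
\begin{align}
\mathsf a\,K_{r+1,s}(\theta_L,\theta)&=K_{r,s}(\theta_L,\theta+\pi b^2)\,C(\beta_{-r,s}),\label{eq-R1}\\
\mathsf a\,\wt K_{r+1,s}(\theta_L,\theta)&=\wt K_{r,s}(\theta_L,\theta+\pi b^2),\label{eq-R2}\\
\wt K_{r,s}(\theta_L,\theta_R)&=K_{r,s}(\theta_L,\theta_R)\,R(\beta_{-r,s};\theta_L,\theta_R),\label{eq-R3}
\end{align}
where $R$ is given by \eqref{eq-FZZ}.
\end{lemma}
\begin{proof}
Here $\mathsf a=(-b^2)^s\Gamma(1-s-rb^2)/\Gamma(1+s-rb^2)$. At $\beta_{-r,s}$ we have $\nu=s-rb^2$. The reflection formula gives
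\[\frac{\Gamma(1+s-rb^2)\Gamma(rb^2-s)}{\Gamma(1-s-rb^2)}=\Gamma(s+rb^2),\qquad\frac1{\Gamma(1-b^2)\sqrt{\sin\pi b^2}}=\frac\Lambda\pi .\]
Hence
\[\frac{C(\beta_{-r,s})}{\mathsf a}=(-1)^sb^{2-2s}\frac\Lambda\pi\,\Gamma(s+rb^2)\Gamma(s-(r+1)b^2)\big[\cos\theta_L+(-1)^s\cos(\theta-r\pi b^2)\big],\]
which proves \eqref{eq-R1}. Identity \eqref{eq-R2} follows from
\[\mathsf a^{-1}=(-1)^sb^{2s}\prod_{i=-s}^{s-1}(r+i/b^2),\qquad\wt P_{r+1,s}(\theta_L,\theta)=\wt P_{r,s}(\theta_L,\theta+\pi b^2).\]

For \eqref{eq-R3} we have $d=s/b-rb$. Shift both $d$ and $-d$ to $rb+s/b$ using \eqref{eq-shift}. This gives
\[\frac{\Gamma_b(-d)}{\Gamma_b(d)}=(2\pi)^{r-s}\,b^{4rs-r-s-rb^2-s/b^2}\,\frac{\prod_{i=-s}^{s-1}\Gamma(r+i/b^2)}{\prod_{i=-r}^{r-1}\Gamma(s+ib^2)} .\]
Put $z_\pm=\frac12(Q-rb-s/b)+\frac{\theta_R\pm\theta_L}{2\pi b}$. Since $S_b(z)S_b(Q-z)=1$, the double sine factor in \eqref{eq-FZZ} equals
\[\prod_\pm\frac{S_b(z_\pm+s/b)}{S_b(z_\pm+rb)}=\prod_\pm\frac{\prod_{j=0}^{s-1}2\sin(\pi(z_\pm+j/b)/b)}{\prod_{j=0}^{r-1}2\sin(\pi b(z_\pm+jb))}=2^{s-r}\frac{\wt P_{r,s}}{P_{r,s}} .\]
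The prefactor in \eqref{eq-FZZ} is $\Lambda^{s/b^2-r}b^{(1-b^2)(s/b^2-r)}$. The product of these three expressions is $\wt K_{r,s}/K_{r,s}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-hem}]
In Steps 1--3 we take $b^2$ irrational, so the hypothesis of Proposition~\ref{prop-fusion} always holds.

\medskip\noindent\textbf{Step 1: $(r,s)=(1,1)$.}
Moving the insertion of weight $0$ from $0$ to $\eps$ adds $(\mu_L-\mu_R)\cL_\phi([0,\eps])$ to $V$. Interpolate linearly and root the length measure, as in the proof of Proposition~\ref{prop-ope}(b). The difference quotient is locally bounded and tends to $(\mu_R-\mu_L)F_\gamma$. So $L_{-1}F_0=K_{1,1}F_{\beta_{-1,1}}$.

\medskip\noindent\textbf{Step 2: from $(1,s)$ to $(1,s+1)$.}
Since $b<1$, these pairs fall under case (i), and
\[K_{1,s}=(-1)^sb^{2-2s}\frac{\Gamma(s)\Gamma(s-b^2)}{\Gamma(1-b^2)}\big(\mu_L+(-1)^s\mu_R\big).\]
Take $\chi=1/b$, $\mu_R\in i\R$ and $\mu_M=-\mu_R$. Here $\mathsf a^{-1}=s(1-s/b^2)$. Lemma~\ref{lem-step}, \eqref{eq-roots} and Proposition~\ref{prop-ope}(a) give the $(1,s+1)$ equation for imaginary $\mu_R$. After pairing with a test function, both of its sides are holomorphic for $\Re\mu_R>0$ and continuous up to the imaginary axis. By Schwarz reflection and the identity theorem they agree throughout.

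\medskip\noindent\textbf{Step 3: from $(r,s)$ to $(r+1,s)$.}
Take $\chi=b$ and $\theta_R=\theta$ with $-\frac\pi2<\Re\theta<\frac\pi2-\pi b^2$. Then $\mu_R$ and $\mu_M=\mu_{\theta+\pi b^2}$ have positive real parts. Assume the same for the other cosmological constants. Apply Lemma~\ref{lem-step} and \eqref{eq-roots}. There are three possibilities.
\begin{itemize}
\item If $(r+1)b^2<s$, then $\beta^\sharp=\beta_{-r,s}<1/b$. Proposition~\ref{prop-ope}(b) and \eqref{eq-R1} give (i) for $(r+1,s)$.
\item If $rb^2<s<(r+1)b^2$, then $\beta^\sharp=\beta_{-r,s}\in(1/b,Q)$ and $2Q-\beta^\sharp-b=\beta_{r+1,-s}$. Proposition~\ref{prop-ope}(c), \eqref{eq-R3} and \eqref{eq-R2} give (ii).
\item If $rb^2>s$, then $\beta^\sharp=\beta_{r,-s}$. Proposition~\ref{prop-ope}(a) and \eqref{eq-R2} give (ii).
\end{itemize}
This proves the equation for an open set of $\mu_R$. It extends to $\Re\mu_R>0$ by holomorphy, and to $\Re\mu\ge0$ by continuity.

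\medskip\noindent\textbf{Step 4: rational $b^2$.}
The inequalities between $rb^2$ and $s$ and the Seiberg bounds are open conditions. Both sides of (i) and (ii) are continuous in $b$ as distributions, by (V1) and the continuity of correlation functions. So (i) and (ii) hold for all $b\in(0,1)$.

\medskip\noindent\textbf{Step 5: the critical case.}
Suppose $(r+1)b^2=s$; every instance of (iii) has this form with $r\ge1$. Take $\chi=b$ and cosmological constants as in Step 3. The numbers $2\lambda-bQ=b^2-2s$ and $2\lambda^\sharp-bQ=b^2$ are not integers, and $(r,s)$ falls under case (i) with $\beta^\sharp=1/b$. Lemma~\ref{lem-step} gives
\[\mathsf a\,D_{r+1,s}F_{\beta_{r+1,s}}=K_{r,s}(\theta_L,\theta+\pi b^2)\,g_{1/b}.\]
The distribution $g_\beta$ is holomorphic at $\beta=1/b$, so $g_{1/b}=\lim_{\beta\uparrow1/b}C(\beta)F_{\beta+b}$. In this limit
\[(Q-\beta-b)\,C(\beta)\to-(\mu_L+\mu_M)/b\ne0 .\]
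Hence $F_Q'$ exists, and $g_{1/b}=-b^{-1}(\mu_L+\mu_M)F_Q'$. Multiply \eqref{eq-R1} by $Q-\beta_{-r-1,s}=(s-(r+1)b^2)/b$ and let $b$ tend to the present value. This identifies the resulting constant as $K^\circ_{r+1,s}$.

It remains to remove the restriction on $\mu_R$. When all cosmological constants are real and as in Step 3, the functions $F_\beta/(Q-\beta)$ are positive and converge as distributions. They are therefore bounded in $L^1_{\rm loc}$ as $\beta\uparrow Q$. Taking real $\theta$ close to $-\pi/2$ makes $\mu_R$ as small as we like. Moreover, $|F_\beta|$ can only increase when each cosmological constant is replaced by a positive number not exceeding its real part. So the pairings of $F_\beta/(Q-\beta)$ with a test function form a locally bounded family of holomorphic functions on $\{\Re\mu_R>0\}$. By Vitali's theorem they converge on this half-plane, and (iii) extends to it by holomorphy.
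\end{proof}

\end{document}
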